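# Regularized Sparse Random Matrices with Arbitrary Dependence: Exact Spectral Edges via Entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deleting a few vertices of a sparse random graph removes the spectral outliers caused by atypical degrees. Sharp results on the remaining spectrum rest on trace computations, which require very precise knowledge of the law of the graph.

We show that a single entropy parameter can replace this knowledge. Let $\kappa$ be the entropy per vertex that a locally tree-like random graph lacks, compared with a uniform graph having the same local neighborhoods. If $\kappa=0$, then for every bounded local matrix, deleting $o(N)$ vertices brings both spectral edges exactly to values determined by the limiting tree. For bounded degrees and arbitrary $\kappa$, deleting a fraction $O(\sqrt\kappa)$ gives any fixed accuracy. No other restriction is placed on the dependence between edges. If $\kappa=0$ and two small obstructions are absent, the whole spectrum converges without deletion, which extends the theorems of Friedman and of Bordenave and Collins to dependent models. We also find the optimal number of deletions for arbitrary random regular graphs, and the exact entropy cost of moving the edge when the degree diverges.

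## 1 Introduction

Let $A$ be the adjacency matrix of the Erdős–Rényi graph $G(N,d/N)$. When $d\ll\log N$, vertices of large degree push $\|A-\mathbb EA\|$ far above $\sqrt d$, and deleting them restores this order [17, 21]. Wang [23] recently made the constant explicit in terms of the degree cutoffs, up to a normalized error of order at least $d^{-1/2}$, and bounded the least singular value when $d\gtrsim\log N$. The cutoffs make the entries dependent. Wang controls this dependence through mixed moments along long nonbacktracking walks, and proposes more general dependence as a goal.

High moments are fragile: conditioning on an event of polynomially small probability can change them completely. We show that the regularized edge is much more stable. Our contributions are the following.

1. *Exact edges under arbitrary dependence.* We identify the regularized edges and bound the number of deletions by an entropy deficit (Theorem 1.4).
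2. *Absence of outliers.* We give conditions under which the full spectrum converges (Theorem 1.6). They yield limits for both extreme singular values under degree cutoffs, at every fixed $d$ (Corollary 1.7).
3. *Optimal regularization.* A random regular graph with entropy deficit $D$ becomes nearly Ramanujan after $k$ deletions, where $\mathbb E[k\log(eN/k)]\lesssim 1+D$. This order is optimal (Theorem 1.8).
4. *Diverging degree.* The entropy needed to move the regularized edge equals the large deviation rate of the Gaussian orthogonal ensemble, or GOE (Theorem 1.9).

### 1.1 Local structure and entropy deficit

Graphs are simple and locally finite. A *marked* graph carries a mark on each vertex and a mark $\xi(u,v)$ on each ordered pair of neighbors, taken from a fixed countable set. Let $B_r(v)$ be the induced marked ball of radius $r$. Let $\widetilde G$ be the forest of universal covers of the components of $G$. Throughout, $G=G_N$ is a random marked graph on $[N]$.

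**Assumption 1.1 (Tree limit).** There is a random rooted marked tree $(T,o)$, with law $\rho$, such that for every $r$ the empirical law of the rooted balls $B_r(v)$, $v\in[N]$, converges in probability to the law of $B_r(o)$.

The *depth-$j$ type* $\tau_j(v)$ is the isomorphism class of the ball of radius $j$ around a lift of $v$ in $\widetilde G$. Equivalently, $\tau_0(v)$ is the mark of $v$ and

$$\tau_{j+1}(v)=\Big(\tau_j(v),\ \text{the multiset }\{(\xi(v,w),\xi(w,v),\tau_j(w)):w\sim v\}\Big).\tag{1}$$

**Definition 1.2 (Entropy deficit).** A law $\pi$ on marked graphs on $[N]$ is *$\ell$-local* if the probability of a graph depends only on its list $(\tau_\ell(v))_{v\in[N]}$. With $\mathsf D$ denoting relative entropy, set

$$D_\ell(G)=\inf_{\pi\ \ell\text{-local}}\mathsf D(\mathrm{Law}(G)\,\|\,\pi),\qquad \kappa=\inf_{\ell}\ \limsup_{N\to\infty}\frac{D_\ell(G_N)}N .$$

The quantity $D_\ell$ is nonincreasing in $\ell$. It measures the structure of $G$ that depth-$\ell$ neighborhoods do not explain. The following laws have $\kappa=0$ (see Appendix A):

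- Erdős–Rényi graphs, block models with the blocks as marks, uniform graphs with given degrees, and random lifts;
- any of these reweighted by a function of the depth-$\ell$ types, or conditioned on an event determined by those types, however unlikely;
- any law at relative entropy $o(N)$ from one of the above, for instance after conditioning on an arbitrary event of probability $e^{-o(N)}$;
- Gibbs measures with infinite-range energies that are uniformly approximable by functions of types.

### 1.2 Spectral edges after regularization

**Definition 1.3 (Local matrix).** Fix $r\ge1$ and $L>0$. A *local rule* $P$ assigns a Hermitian matrix $P_T$ to each marked tree $T$. The entry $P_T(u,v)$ vanishes if $\mathrm{dist}(u,v)>r$, and otherwise depends only on the isomorphism class of $(B_r(u),u,v)$. All absolute row sums are at most $L$. Let $R$ be a Hermitian kernel on depth-$r$ types with $|R|\le L$. The associated *local matrix* is $M_G=P_G-R_G$, where

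$$P_G(u,v)=\sum_{\tilde v\text{ lift of }v}P_{\widetilde G}(\tilde u,\tilde v),\qquad R_G(u,v)=\frac1NR(\tau_r(u),\tau_r(v)),$$

and $\tilde u$ is any lift of $u$.

Examples are adjacency matrices and Laplacians with degree cutoffs, their versions with bounded weights, and hypergraph adjacency matrices with cutoffs, read on the incidence graph. The term $R_G$ allows centering. A real polynomial in a local rule is a local rule, and the map $P\mapsto P_G$ respects polynomials.

The tree gives two limiting objects. The first is the expected spectral measure $\nu$ of $P_T$ at the root. The second is the bounded self-adjoint operator on $L^2(\rho)$ given by

$$(\mathcal Mg)(T,o)=\sum_vP_T(o,v)\,g(T,v)-\int R(\tau_r(o),\tau_r(o'))\,g(T',o')\,d\rho(T',o').$$

It describes vectors that can be computed from local neighborhoods. Put

$$\Lambda=\operatorname{supp}\nu\cup\operatorname{spec}\mathcal M,\qquad \lambda_\nu=\max\operatorname{supp}\nu,\qquad\lambda_\star=\max\Lambda .$$

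Let $\mathrm{del}(M,\lambda)$ be the least number of indices whose deletion leaves a principal submatrix with no eigenvalue above $\lambda$. The following procedure achieves our upper bound on this number.

> **Algorithm 1 (Spectral regularization).** Input: $M$ and $\lambda$. Start with $I=[N]$ and loads $y_v=0$. While $M_I$ has an eigenvalue above $\lambda$:
> 1. Take a unit top eigenvector $\psi$ of $M_I$.
> 2. Add $a|\psi_v|^2$ to each $y_v$, $v\in I$, where $a$ is the largest number that keeps all loads at most one.
> 3. Remove from $I$ the vertices of load one.

**Theorem 1.4 (Regularized edge).** *Suppose Assumption 1.1 holds. For an integer $\Delta\ge1$, let*

$$\varepsilon_\Delta=\Delta\sqrt\kappa+\rho\big(|B_{2r+2}(o)|>\Delta\big).$$

*(i) For all $\delta\in(0,1]$ and $\Delta\geq1$,*

$$\limsup_{N\to\infty}\frac{\mathbb E\,\mathrm{del}(M_G,\lambda_\star+\delta L)}N\le\frac{544\log(24/\delta)}{\delta}\,\varepsilon_\Delta .$$

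*(ii) For every $\lambda<\lambda_\star$ there is $c>0$ such that $\mathrm{del}(M_G,\lambda)\ge cN$ with high probability.*

*In particular, if $\kappa=0$, there are sets $I$ with $|I|=N-o_{\mathbb P}(N)$ such that the extreme eigenvalues of $(M_G)_I$ converge in probability to $\max\Lambda$ and $\min\Lambda$.*

The constant depends neither on the marks nor on the depth $\ell$ in Definition 1.2. This uniformity is what allows dependence of unbounded range, and limits that are not Galton–Watson trees.

### 1.3 Convergence of the whole spectrum

**Assumption 1.5 (No small obstructions).**

(a) For every $\eta>0$ there is $\alpha>0$ such that, with high probability, every set of $k\le\alpha N$ vertices spans at most $(1+\eta)k$ edges.

(b) With high probability, every ball of $\widetilde G$ has positive probability under $\rho$.

**Theorem 1.6 (No outliers).** *Suppose Assumptions 1.1 and 1.5 hold and $\kappa=0$. For every local matrix, $\operatorname{spec}M_G\to\Lambda$ in Hausdorff distance, in probability.*

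Uniform regular graphs and uniform lifts satisfy these hypotheses, so the limits found by Friedman [18] and Bordenave and Collins [10] are special cases. Their theorems are not used in the proof.

Each hypothesis excludes a different source of outliers. A disjoint union of two random regular graphs of equal size has $\kappa>0$. A planted clique violates (a), and a single vertex of exceptional degree violates (b).

**Corollary 1.7 (Degree cutoffs).** *Fix $d>0$ and integers $U_{\rm r}\ge1$ and $0\le L_{\rm c}\le U_{\rm c}$. Let $G$ be a random bipartite graph on $n$ rows and $m$ columns, with the sides as marks and with $n/m$ converging in $(0,\infty)$. Suppose that $\kappa=0$, that Assumption 1.5(a) holds, and that $G$ has the same local limit as the model with independent edges of probability $p=d/\sqrt{nm}$.*

*Retain the rows of degree at most $U_{\rm r}$. Retain the columns of degree at most $U_{\rm c}$ that have at least $L_{\rm c}$ retained neighbors. Let $X$ be the retained biadjacency matrix, with $p$ subtracted from each entry. Then the maximum and minimum of $\|Xy\|$ over unit vectors $y$ converge in probability to constants depending only on $d$, $\lim n/m$ and the cutoffs.*

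This is the rectangular regularization of [23].

### 1.4 Optimal number of deletions

Let $\mathcal G_N$ be the set of $d$-regular graphs on $[N]$. For $G\in\mathcal G_N$, let $k(G)$ be the least number of vertices whose deletion leaves a set $I$ with

$$\big\|(A-\tfrac dN\mathbf 1\mathbf 1^*)_I\big\|\le2\sqrt{d-1}+\delta .$$

We write $\mathsf H$ for Shannon entropy.

**Theorem 1.8 (Arbitrary random regular graphs).** *Fix $d\ge3$ and $0<\delta<d-2\sqrt{d-1}$. There are $C,c>0$ such that every random element $G$ of $\mathcal G_N$, with $D=\log|\mathcal G_N|-\mathsf H(G)$, satisfies*

$$\mathbb E\Big[k(G)\log\frac{eN}{k(G)}\Big]\le C(1+D).$$

*Conversely, for each even $m$ with $d<m\le N/2$, some law has $D\le Cm\log(eN/m)$ and $k(G)\ge cm$ almost surely.*

### 1.5 Diverging degree

Let $\pi_N$ be the law of a graph with independent edges of probabilities $p_{ij}$, where $d=\max_i\sum_jp_{ij}\to\infty$ and $\max p_{ij}=O(d/N)$. Set $X=(A-(p_{ij}))/\sqrt d$.

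**Theorem 1.9 (Exact entropy cost).**

*(i) If $\mathsf D(\mathrm{Law}(G_N)\|\pi_N)=o(N)$, then $\mathrm{del}(\pm X,2+\delta)=o_{\mathbb P}(N)$ for every $\delta>0$.*

*(ii) If all edge probabilities equal $p\to0$, then for $\lambda>2$,*

$$\lim_{\varepsilon\downarrow0}\lim_{N\to\infty}\frac1N\log\pi_N\big(\mathrm{del}(X,\lambda)\ge\varepsilon N\big)=-\mathcal I(\lambda),\qquad \mathcal I(\lambda)=\frac12\int_2^\lambda\sqrt{s^2-4}\,ds .$$

*The inner limit may be read as either $\limsup$ or $\liminf$.*

Thus $\mathcal I(\lambda)$ is the infimal relative entropy per vertex needed to move the regularized edge above $\lambda$ with high probability. Conditioning approaches this cost. No law does better, by the standard inequality

$$\mu(E)\log\frac1{\pi(E)}\le\mathsf D(\mu\|\pi)+\log2 .\tag{2}$$

### 1.6 Quadratic forms on bounded vectors

For a Hermitian matrix $B$, let

$$\Phi(B)=\max\{x^*Bx:\ x\text{ complex},\ \|x\|_\infty\le1\}.$$

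Our main probabilistic estimate takes the place of a bound on the nonbacktracking spectral radius.

**Proposition 1.10.** *Under Assumption 1.1, $\limsup_N N^{-1}\mathbb E\,\Phi(M_G-\lambda_\star)\le68L\varepsilon_\Delta$ for every $\Delta$.*

### 1.7 Related literature

**Regularization.** Concentration after regularization goes back to [17, 21]. The nonbacktracking approach to sharp constants is developed in [7, 16, 23]. Passing from bounded test vectors to a large submatrix follows the use of Grothendieck factorization in [21]. Algorithm 1 is a version of filtering from robust statistics [14]. The separate treatment of localized vectors is in the spirit of [19].

**Absence of outliers.** The results of [10, 18] and the polynomial method of [12] use precise information on expected traces; see the survey [8]. Recent work treats irregular random graphs [15] and the degree regular block model [25]. In [25], an operator on functions of the limiting tree also appears. We know of no earlier theorem that gives exact edges from an entropy hypothesis on an otherwise arbitrary law.

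**Entropy on trees.** Lemma 3.1 is a conditional form of the star–edge inequality underlying Bowen's $f$-invariant [11], the Bordenave–Caputo entropy [9], and the theory of typical processes [3, 4]. Rewiring that preserves types appears in [9, 22]. Backhausz and Szegedy [4] combined such inequalities with Gaussian smoothing and discretization to study eigenvectors.

The closest work in method is Austin's entropy proof of strong convergence for Haar unitaries [2]. It also uses log-determinants on balls and small perturbations of a reference covariance. Graphs lack the unitary invariance used there, so non-Gaussian statistics must be controlled. Here they contribute only at fourth order in the perturbation.

**Gaussian comparison.** Comparing sparse and Gaussian optimization problems through free energies is standard; see [13]. We carry out such a comparison at exponential scale and then apply [6].

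### 1.8 Organization and notation

Section 2 reduces the main results to Lemma 2.4, which is proved in Section 3. Section 4 lists open questions. The appendices verify the examples and collect two facts on Gaussian entropy.

We write $M_I$ for a principal submatrix, $\mathsf h$ for differential entropy, and $\mathsf I$ for mutual information. Complex Gaussian vectors are centered and circularly symmetric. We set $0\log\infty=0$, and $N$ may run along a subsequence.

Assumption 1.1 has four standard consequences.

- Empirical laws of balls converge in total variation, since there are countably many balls.
- Only $o_{\mathbb P}(N^2)$ pairs of vertices lie within any fixed distance.
- The law $\rho$ satisfies the mass transport principle $\mathbb E\sum_vf(T,o,v)=\mathbb E\sum_vf(T,v,o)$; see [1].
- Almost surely, $\operatorname{spec}P_T\subset\operatorname{supp}\nu$. Indeed, if a continuous $\varphi\ge0$ vanishes on $\operatorname{supp}\nu$, then $\varphi(P_T)(o,o)=0$. By mass transport, the whole diagonal of $\varphi(P_T)$ vanishes.

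## 2 Proofs of Main Results

The proofs have two parts.

- *Deterministic part.* The quantity $\Phi$ controls the number of deletions. Together with a bound on small submatrices, it also controls the top eigenvalue.
- *Probabilistic part.* The entropy deficit controls $\Phi$.

### 2.1 Deterministic comparisons

**Lemma 2.1 (Deletion).** *If $B$ is Hermitian, $\|B\|\le b$ and $0<\delta\le b$, then Algorithm 1 with input $(B,\delta)$ deletes at most $8\delta^{-1}\log(6b/\delta)\,\Phi(B)$ indices.*

*Proof.* Let $Y$ be the sum of the matrices $a\psi\psi^*$ over all rounds. Then $Y\succeq0$ and

$$Y_{vv}\le1,\qquad \operatorname{tr}Y\ge N-|I|,\qquad\operatorname{tr}(BY)\ge\delta\operatorname{tr}Y.\tag{3}$$

Let $z$ be complex Gaussian with covariance $Y$. Put $x_v=z_v\mathbf 1\{|z_v|\le K\}$, where $K^2=4\log(6b/\delta)$. Each $|z_v|^2$ is exponential with mean $Y_{vv}\le1$, so $\mathbb E\|z-x\|^2\le2e^{-K^2/2}\operatorname{tr}Y$. By Cauchy–Schwarz,

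$$\mathbb E|z^*Bz-x^*Bx|\le3be^{-K^2/4}\operatorname{tr}Y=\tfrac\delta2\operatorname{tr}Y .$$

Hence $K^2\Phi(B)\ge\mathbb Ex^*Bx\ge\frac\delta2\operatorname{tr}Y$. ∎

**Lemma 2.2 (Localized vectors).** *Let $U\subset[N]$, and let $B_r(U)$ be its $r$-neighborhood. Suppose that, for all $k$, any $k$ vertices of $B_r(U)$ span at most $(1+\eta)k$ edges. Then*

$$\lambda_{\max}((P_G)_U)\le\max\operatorname{spec}P_{\widetilde G}+r\eta L .$$

*Proof.* By the fractional Hall theorem, each edge of $B_r(U)$ can split a unit mass between its endpoints so that no vertex receives more than $1+\eta$. Dividing by $1+\eta$ gives a fractional matching in the edge–vertex incidence graph. That graph is bipartite, so the fractional matching is the mean of a random matching. Let $F$ be the set of matched edges. Each edge of $B_r(U)$ lies in $F$ with probability at least $1-\eta$, and each component of $([N],F)$ has at most one cycle.

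The entry $P_G(u,v)$ is a sum over nonbacktracking walks from $u$ to $v$ of length at most $r$. Let $P^F$ keep only the walks inside $F$. A walk starting in $U$ is discarded with probability at most $r\eta$. Thus $(P_G-\mathbb EP^F)_U$ has absolute row sums, and hence norm, at most $r\eta L$.

On a tree component of $F$, the matrix $P^F$ is a compression of $P_{\widetilde G}$. A component with one cycle has a $\mathbb Z$-cover that is a subtree of $\widetilde G$. Lifting a test vector to $n$ consecutive fundamental domains reproduces its Rayleigh quotient as $n\to\infty$. Therefore $\lambda_{\max}(P^F)\le\max\operatorname{spec}P_{\widetilde G}$, and averaging over $F$ finishes the proof. ∎

**Lemma 2.3 (Separation of scales).** *Let $B$ be Hermitian of size at most $N$, with absolute row sums at most $b$. Let $K\ge2$ be an integer and $a\geq0$. If all principal submatrices of size at most $N/K^2$ have top eigenvalue at most $a$, then*

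$$\lambda_{\max}(B)\le a+4b/\sqrt K+K^{2K}\Phi(B)/N .$$

*Proof.* Let $\|x\|^2=N$. For some $0\le j<K$, the coordinates with $K^j<|x_v|\le K^{j+1}$ carry squared mass at most $N/K$. Removing them changes $x^*Bx$ by at most $2bN/\sqrt K$.

Write the rest as $x'+x''$, where $x'$ holds the coordinates of modulus at most $K^j$. Then $x'^*Bx'\le K^{2K}\Phi(B)$. The support of $x''$ has size at most $N/K^2$, so $x''^*Bx''\le aN$. Finally, $\|x''\|_1\le NK^{-j-1}$, so the cross terms total at most $2bN/K$. ∎

### 2.2 Proof of Theorem 1.4

The matrix $M_G-\lambda_\star$ has absolute row sums at most $4L$. Lemma 2.1 and Proposition 1.10 give (i).

For (ii), first let $\lambda<\lambda_\nu$. Convergence of fixed moments shows that the empirical spectral law of $P_G$ tends to $\nu$. The same holds for $M_G$, since $R_G$ has Frobenius norm at most $L$. So $M_G$ has at least $cN$ eigenvalues above $\lambda$ with high probability, and interlacing gives the claim.

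Otherwise $\lambda<\max\operatorname{spec}\mathcal M$. Bounded functions of types are dense in $L^2(\rho)$, so some such function $\varphi$, with $|\varphi|\le1$, satisfies $\langle\varphi,(\mathcal M-\lambda)\varphi\rangle>0$. Evaluating $\varphi$ on $G$ gives a vector $g$ with $g^*(M_G-\lambda)g\ge c'N$ with high probability. Setting $k$ coordinates to zero changes this form by at most $2(2L+|\lambda|)k$. This proves (ii).

For the last assertion, apply (i) to $\pm M_G$, let $\Delta\to\infty$, and let $\delta$ tend to zero slowly with $N$. Part (ii) supplies the matching bounds. ∎

### 2.3 Proofs of Theorem 1.6 and Corollary 1.7

*Step 1: The top eigenvalue.* A finitely supported test vector on $\widetilde G$ sees only finite balls. Assumption 1.5(b) therefore gives $\max\operatorname{spec}P_{\widetilde G}\le\lambda_\nu$.

Fix $\eta>0$ and take $\alpha$ from Assumption 1.5(a). For every $U$ and $\Delta$,

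$$|B_r(U)|\le\Delta|U|+\#\{v:|B_{2r}(v)|>\Delta\}.$$

Choose $\Delta$ and then $K$ large. With high probability, $|B_r(U)|\le\alpha N$ whenever $|U|\le N/K^2$. For such sets, $\|(R_G)_U\|\le L/K^2$. By Lemma 2.2, we may apply Lemma 2.3 to $M_G-\lambda_\star$ with $a=r\eta L+L/K^2$.

Proposition 1.10 gives $\Phi(M_G-\lambda_\star)=o_{\mathbb P}(N)$. Let $N\to\infty$, then $K\to\infty$, then $\eta\to0$. Together with Theorem 1.4(ii), this yields

$$\lambda_{\max}(M_G)\to\lambda_\star\quad\text{in probability}.\tag{4}$$

*Step 2: The whole spectrum.* The entries of $NP_GR_G$ are bounded functions of pairs of depth-$2r$ types. The entries of $NR_G^2$ are uniformly within $o_{\mathbb P}(1)$ of the kernel obtained by integrating the middle type against $\rho$. Hence, for real $z$, the matrix $-(M_G-z)^2$ is within $o_{\mathbb P}(1)$ in norm of a local matrix with rule $-(P-z)^2$ and limiting operator $-(\mathcal M-z)^2$.

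Applying (4) to this matrix gives $\mathrm{dist}(z,\operatorname{spec}M_G)\to\mathrm{dist}(z,\Lambda)$. These functions of $z$ are $1$-Lipschitz, so the convergence is uniform on $[-2L,2L]$. This proves Theorem 1.6.

*Step 3: The corollary.* Retention is determined by depth-two types. So the zero-padded Hermitian dilation of $X$ is within $o(1)$ in norm of a local matrix $M$. Let $E$ be the coordinate projection onto the retained columns. As in Step 2, $EM^2E+c(1-E)$ is within $o_{\mathbb P}(1)$ of a local matrix.

Assumption 1.5(b) holds because the limiting offspring laws are Poisson. Apply Theorem 1.6 with $c=0$ for the maximum, and with a large $c$ for the minimum. ∎

### 2.4 Proof of Theorem 1.8

Let $\pi$ be the uniform law on $\mathcal G_N$. Put $M=A-\frac dN\mathbf 1\mathbf 1^*$, $\lambda_0=2\sqrt{d-1}$ and $f(j)=j\log(eN/j)$. On $[1,N]$, the function $f$ is increasing and $j\le f(j)\le N$. We regard $A$ as the rule, with $r=2$ and $L=d$, that keeps edges between vertices of degree at most $d$.

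We use three facts about the pairing model [24]. It is simple with probability bounded below. A statistic that changes by $O(1)$ under a switching deviates from its mean by $\varepsilon N$ with probability $e^{-\Omega(N)}$. Finally, $|\mathcal G_N|\asymp(dN/e)^{dN/2}/(d!)^N$.

*Step 1: Bounded vectors.* For each $\omega>0$ there are $C,c>0$ with

$$\pi\big(\Phi(\pm M-\lambda_0)>\omega N\big)\le Ce^{-cN}.\tag{5}$$

Otherwise one of these events has probability $e^{-o(N)}$ along a subsequence, and the law conditioned on it has $\kappa=0$. Under $\pi$, a positive fraction of non-tree balls is exponentially unlikely, by the switching bound. So the conditioned law satisfies Assumption 1.1 with the $d$-regular tree. There $\mathcal M=0$ and $\operatorname{supp}\nu=[-\lambda_0,\lambda_0]$, which contradicts Proposition 1.10.

*Step 2: Dense sets.* Fix $\eta\in(0,1)$. Call a set of $i$ vertices *dense* if it spans more than $(1+\eta)i$ edges. Pair its half-edges one at a time. For a sufficiently small $\alpha$ and $i\le2\alpha N$, the probability that a dense set of size $i$ exists is at most

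$$C(eN/i)^i\,2^{di}\,(2i/N)^{(1+\eta)i}\le Ce^{-\eta f(i)/2}.$$

Fix $1\le j\le\alpha N$. Outside an event of probability $Ce^{-\eta f(j)/4}$, no dense set has size in $[j,2\alpha N]$. Let $S$ be a largest dense set of size less than $j$, or the empty set if there is none. Then $S^c$ contains no dense set of size at most $\alpha N$, because its union with $S$ would be a larger dense set.

*Step 3: Change of measure.* For $U\subset S^c$ with $|U|\le\alpha N$, Lemma 2.2 applied to the graph induced on $U$ gives $\|A_U\|\le\lambda_0+2\eta d$. Choose $\eta$ small, then $K\ge\alpha^{-1/2}$ large, then $\omega$ small. Outside the events in (5), Lemma 2.3 gives $\|M_{S^c}\|\le\lambda_0+\delta$. Hence

$$\pi(k(G)\ge j)\le Ce^{-cf(j)}$$

for $j\le\alpha N$. By monotonicity this extends to all $j\le N$, after adjusting the constants. It follows that $\mathbb E_\pi e^{cf(k)/2}\le C'$. The variational formula for relative entropy now gives $\frac c2\mathbb Ef(k)\le D+\log C'$.

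*Step 4: Optimality.* Take the disjoint union of independent uniform $d$-regular graphs on $[m]$ and on its complement. The formula for $|\mathcal G_N|$ gives $D\le\frac d2f(m)+O(1)$. The vector $x=\mathbf 1_{[m]}-\frac mN\mathbf 1$ satisfies $Mx=dx$, $\|x\|_\infty\le1$ and $\|x\|^2\ge m/2$. Setting $k$ coordinates to zero changes $x^*(M-\lambda_0-\delta)x$ by at most $6dk$. Thus $k(G)\ge(d-\lambda_0-\delta)m/(12d)$. ∎

### 2.5 Proof of Theorem 1.9

Work under $\pi_N$. Let $W$ be the real symmetric Gaussian matrix with independent centered entries having the same variances $\sigma_{ij}^2$ as $X$. Then $\sum_j\sigma_{ij}^2\le1$ and $\sigma_{ij}^2=O(1/N)$. For real $B$, let $\|B\|_{\infty\to1}$ be the maximum of $x^{\mathsf T}By$ over sign vectors. For complex vectors bounded by one, $|x^*By|\le4\|B\|_{\infty\to1}$.

Let $Z\in\{X,W\}$ and fix $\theta>0$. Let $x$ be a sign vector on $U$, padded with zeros, and let $y$ be a sign vector on $[N]$. For large $N$ we have $\mathbb Ee^{\theta x^{\mathsf T}Zy}\le e^{4\theta^2|U|}$. A union bound gives

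$$\mathbb P\Big(\max_{|U|\le\varepsilon N}\|Z_{U\times[N]}\|_{\infty\to1}>uN\Big)\le e^{N(2-\theta u+4\theta^2\varepsilon)}.\tag{6}$$

In particular, for any $a>0$, we have $\|Z\|_{\infty\to1}\le(a+6)N$ outside an event of probability $e^{-aN}$.

For $\lambda>2$, define

$$\overline J_Z(\lambda)=\lim_{\omega\downarrow0}\limsup_N\frac1N\log\mathbb P(\Phi(Z-\lambda)\ge\omega N),$$

and define $\underline J_Z$ in the same way with $\liminf$.

*Step 1: The rates agree for $X$ and $W$.* Fix $a,\omega>0$. For a finite net $\mathcal N$ of the unit disc, put

$$F(Z)=\beta^{-1}\log\sum_{x\in\mathcal N^N}e^{\beta x^*(Z-\lambda)x}.$$

Choose a fine net and then a large $\beta$, so that $|F(Z)-\Phi(Z-\lambda)|\le\omega N$ whenever $\|Z\|_{\infty\to1}\le(a+6)N$. Let $\psi$ be smooth and nondecreasing, equal to $-a$ below $2\omega$ and to $0$ above $3\omega$. Then $g=\exp(N\psi(F/N))$ satisfies

$$\mathbb P(\Phi(Z-\lambda)\ge4\omega N)-e^{-aN}\le\mathbb Eg(Z)\le\mathbb P(\Phi(Z-\lambda)\ge\omega N)+2e^{-aN}.$$

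As a function of one entry $s$, the first three derivatives of $\log g$ are bounded independently of $N$. So $|g''(0)|\le Cg(0)$ and $|g'''(s)|\le Ce^{C|s|}g(0)$. By Taylor's formula, replacing $X_{ij}$ with $W_{ij}$ multiplies the conditional expectation of $g$ by $1+O(\sigma_{ij}^2d^{-1/2})$. Thus $\mathbb Eg(X)=e^{o(N)}\mathbb Eg(W)$. Since $a$ is arbitrary, $\overline J_X=\overline J_W$ and $\underline J_X=\underline J_W$.

*Step 2: Comparison with deletions.* Suppose that deleting $U$ leaves no eigenvalue above $\lambda$. Then $\Phi(X-\lambda)\le8\|X_{U\times[N]}\|_{\infty\to1}$. Apply (6) with $u=\omega/9$, a large $\theta$, and $\varepsilon=\theta^{-2}$. It shows that the limit in (ii), taken with $\liminf$, is at least $\underline J_X(\lambda)$.

Conversely, suppose $\|X\|_{\infty\to1}\le(a+6)N$. Run Algorithm 1 on $(\pm X,b)$ with real eigenvectors. Grothendieck's inequality gives $|\operatorname{tr}(XY)|\le2\|X\|_{\infty\to1}$ for the matrices $Y$ in (3). With $b=8(a+6)/\varepsilon$, at most $\varepsilon N/2$ deletions therefore leave a matrix of norm at most $b$.

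Fix $\lambda'\in(2,\lambda)$, and apply Lemma 2.1 to the remaining matrix minus $\lambda'$. We find that $\mathrm{del}(X,\lambda)\ge\varepsilon N$ forces $\Phi(X-\lambda')\ge\omega N$, with $\omega>0$ independent of $N$. So the limit in (ii), taken with $\limsup$, is at most $\overline J_X(\lambda')$. This step did not use equal edge probabilities.

*Step 3: Gaussian rates.* By [5, Theorem 1.1], $\mathbb E\|W\|\le2+o(1)$. Gaussian concentration then gives $\overline J_W(\lambda)<0$ for $\lambda>2$. The same argument applies to $-X$, and (2) proves (i).

In case (ii), $W$ is a GOE matrix with its diagonal removed, scaled by $1+o(1)$. These changes alter $\Phi$ by more than $\omega N$ only with superexponentially small probability. We may thus take $W$ to be GOE. By [6, Theorem 6.2], $\mathbb P(\lambda_{\max}(W)\ge\lambda)=e^{-N\mathcal I(\lambda)+o(N)}$, so $\overline J_W\le-\mathcal I$.

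For large $b$, the event $\{\lambda_{\max}(W)\ge\lambda+\delta,\ \|W\|\le b\}$ has probability $e^{-N\mathcal I(\lambda+\delta)+o(N)}$. The top eigenvector, scaled to norm $\sqrt N$, is uniform and independent of the eigenvalues. On this event, truncating it at a large constant $K$ gives $\Phi(W-\lambda)\ge\delta N/(2K^2)$ with conditional probability at least $1/2$. Hence $\underline J_W(\lambda)\ge-\mathcal I(\lambda+\delta)$. Continuity of $\mathcal I$ completes the proof. ∎

### 2.6 Proof of Proposition 1.10

Let $\Pi_m$ be the orthogonal projection that averages a vector over each class of vertices with the same depth-$m$ type. The next lemma says that a bounded vector invisible to local statistics obeys the spectral bound of the tree.

**Lemma 2.4 (Centered vectors).** *Suppose Assumption 1.1 holds. For every $\Delta\ge1$ and $\omega>0$ there is $m_0$ with the following property. If $x=x(G_N)$ satisfies $\|x\|_\infty\le1$ and $\Pi_{m_0}x=0$, then*

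$$\limsup_N\frac1N\,\mathbb E\,x^*(P_G-\lambda_\nu)x\le17L\varepsilon_\Delta+\omega .$$

Assume the lemma, and take $m_0\ge r$. Let $B=M_G-\lambda_\star$, and let $x=x(G)$ attain $\Phi(B)$. Fix an integer $J$. By orthogonality, some $m\in\{m_0+jr:0\le j<J\}$ satisfies $\|(\Pi_{m+r}-\Pi_m)x\|^2\le N/J$.

Put $g=\Pi_mx$ and $y=x-\Pi_{m+r}x$. The vector $Bg$ is a function of depth-$(m+r)$ types, so $y^*Bg=0$. Also $R_Gy=0$. Therefore

$$x^*Bx\le g^*Bg+y^*(P_G-\lambda_\nu)y+8LN/\sqrt J .$$

Write $g_v=\varphi(\tau_m(v))$ with $|\varphi|\le1$. Convergence in total variation gives, uniformly in $\varphi$,

$$N^{-1}g^*Bg=\langle\varphi,(\mathcal M-\lambda_\star)\varphi\rangle+o_{\mathbb P}(1)\le o_{\mathbb P}(1).$$

This error is bounded, so its expectation also tends to zero. Apply Lemma 2.4 to $y/2$, and then let $J\to\infty$ and $\omega\to0$. ∎

## 3 Entropy Counting and Gaussian Perturbation

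We now prove Lemma 2.4. A counting inequality bounds the entropy of any field on the graph by its local entropies, plus the deficit. For a Gaussian field with covariance $Q^{-1}$, the entropy and its local expression agree. Adding $tx$ leaves the entropy unchanged, but changes the local expression by $t^2x^*Qx+O(t^4N)$. Thus $x^*Qx$ cannot be very negative.

By scaling, assume $L=1$. We may also assume $\kappa<\infty$. Fix $\delta\in(0,1]$, $t>0$ and an integer $q$, all to be chosen at the end. The rule

$$Q=\lambda_\nu+\delta-P$$

has absolute row sums at most $3$, and $Q_T\succeq\delta$ almost surely.

### 3.1 Step 1: Labels and good vertices

Give the vertices independent uniform labels in $[q]$, independently of $G$, and include them in the marks. Call the result $\widehat G$. By Chebyshev's inequality, it satisfies Assumption 1.1 with the independently labelled tree as its limit. Taking the product of an $\ell$-local law with the law of the labels shows that $D_\ell(\widehat G)\le D_\ell(G)$. In this section, types include labels unless stated otherwise.

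Call a vertex *good* if its depth-$(2r+2)$ type has at most $\Delta$ vertices, all with different labels. Let $V^\circ$ be the set of good vertices. Then

$$\limsup_N N^{-1}\,\mathbb E(N-|V^\circ|)\le\rho(|B_{2r+2}(o)|>\Delta)+\Delta^2/q .\tag{7}$$

For a vertex $v$ and an edge $e=uv$, define

$$C_v=V^\circ\cap B_r(v),\qquad C_e=C_u\cap C_v .$$

Call $v$ *active* if $C_v\ne\varnothing$. If $w$ is good, then $B_{2r+1}(w)$ is a tree. Hence, for active $v$, the ball $B_{r+1}(v)$ is a tree on at most $\Delta$ vertices with different labels.

A good vertex $w$ belongs to $C_v$ exactly when $v$ is a vertex of the tree $B_r(w)$. It belongs to $C_e$ exactly when $e$ is an edge of that tree. Consequently,

$$\#\{v:w\in C_v\}-\#\{e:w\in C_e\}=1,\qquad\sum_e|C_e|^2\le\Delta^2N .\tag{8}$$

### 3.2 Step 2: The counting inequality

Fix $\ell\ge3r+3$ and a finite set $\mathcal A$ of depth-$\ell$ types of active vertices. A vertex is *free* if its type lies in $\mathcal A$. An edge is free if both endpoints are free. Let $\beta$ be the probability that the root of the labelled tree is active but not free. Enlarging $\mathcal A$ makes $\beta$ arbitrarily small.

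Orient each free edge from the smaller label to the larger. The *color* of a free edge $(u,v)$ is

$$c=\big(\tau_{\ell-1}(u),\xi(u,v),\xi(v,u),\tau_{\ell-1}(v)\big).$$

There are finitely many colors. Let $n_a$ count the vertices of type $a\in\mathcal A$, and let $n_c$ count the free edges of color $c$.

For a function $Y$ on $V^\circ$, its *pattern* $Y[C]$ is its restriction to $C$, indexed by labels. The type of $v$ determines the label set of $C_v$, and the color of $e$ determines that of $C_e$. Let $\mu_a$ be the empirical law of $Y[C_v]$ over vertices of type $a$. Let $\mu_c$ be the empirical law of $Y[C_e]$ over free edges of color $c$. Empty classes are omitted from all sums.

**Lemma 3.1 (Counting).** *Let $\mathcal Y$ be a fixed finite set, and let $Y:V^\circ\to\mathcal Y$ have any joint law with $\widehat G$. Then*

$$\mathsf H(Y\mid\widehat G)\le\mathbb E\Big[\sum_an_a\mathsf H(\mu_a)-\sum_cn_c\mathsf H(\mu_c)\Big]+D_\ell(G)+\beta N\log|\mathcal Y|+o(N).$$

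### 3.3 Step 3: A Gaussian field attaining equality

Let $Q^\circ$ be the compression of $Q$ to the good vertices. On the labelled tree, put $\Gamma=(Q_T^\circ)^{-1}$, so that $\frac13\preceq\Gamma\preceq\delta^{-1}$. We write $\Gamma_C^{-1}$ for the inverse of the block $\Gamma_C$, padded with zeros.

**Lemma 3.2 (Tree identities).** *Almost surely,*

$$Q_T^\circ=\sum_v\Gamma_{C_v}^{-1}-\sum_e\Gamma_{C_e}^{-1}.\tag{9}$$

*Moreover,*

$$\mathbb E\big[\mathbf 1_{o\in V^\circ}(\log\Gamma)(o,o)\big]=\mathbb E\Big[\log\det\Gamma_{C_o}-\frac12\sum_{e\ni o}\log\det\Gamma_{C_e}\Big].\tag{10}$$

Both lemmas are proved in Section 3.6.

On the finite graph, $Q^\circ$ need not be positive, so we approximate its inverse. Fix $0<\gamma<1/6$. Choose a real polynomial $p$ that is within $\gamma$ of $s\mapsto1/\max(s,\delta)$ on $[-3,3]$. On every labelled graph or tree, the matrix $K=p(Q^\circ)$ on $V^\circ$ satisfies

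$$1/6\preceq K\preceq2/\delta ,$$

and its entries vanish beyond a fixed distance. On the limiting tree, $\|K-\Gamma\|\le\gamma$.

Now choose $\ell\geq 3r+3$ large enough for two conditions to hold. First, $\limsup_ND_\ell(G)/N\le\kappa+\gamma$. Second, on trees, $\tau_{\ell-1}(v)$ determines the block $K_{C_v}$ indexed by labels. This defines matrices $K_a$ and $K_c$, of sizes $k_a,k_c\le\Delta$. They equal the actual blocks of $K$ on $\widehat G$ at all but $o_{\mathbb P}(N)$ free vertices and edges. We set

$$m_0=\ell+r .$$

Let $Q'$ be the sum of the matrices $K_a^{-1}$, placed on $C_v$ for each free vertex $v$ of type $a$, minus the corresponding sum of the matrices $K_c^{-1}$ over free edges. From now on, constants in $O(\cdot)$ depend only on $\Delta,\delta,t$. We claim that

$$\mathbb E\Big[\sum_an_a\log\det K_a-\sum_cn_c\log\det K_c-\log\det K\Big]=O(\gamma+\beta)N+o(N),\tag{11}$$

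$$\mathbb E\sum_{w,w'}|(Q'-Q^\circ)(w,w')|=O(\gamma+\beta)N+o(N),\tag{12}$$

$$\mathbb E\Big[\sum_an_ak_a-\sum_cn_ck_c-|V^\circ|\Big]=O(\beta)N+o(N).\tag{13}$$

Indeed, after division by $N$, each expression is an average of bounded local quantities, so it converges to its counterpart on the tree. For $\log\det K$, first approximate $\log p$ uniformly by polynomials on $[-3,3]$.

On the tree, replacing $K$ by $\Gamma$ costs $O(\gamma)$. Restoring the active vertices that are not free, and the at most $\Delta$ edges at each of them, costs $O(\beta)$ by mass transport. The resulting expressions vanish by (10), (9) and (8), respectively.

### 3.4 Step 4: Perturbing the field

Let $x$ be as in Lemma 2.4. Given $\widehat G$, let $W$ be complex Gaussian on $V^\circ$ with covariance $K$.

Let $1/\eta$ be a large integer. Partition the square $[-1/\eta,1/\eta)^2\subset\mathbb C$ into cells of side $\eta$, and take its complement as one more cell. Write $[z]_\eta$ for the cell containing $z$, applied coordinatewise to vectors. We use Lemma 3.1 with

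$$Y_w=[W_w+tx_w]_\eta .$$

Put $u_\eta=\log(\pi e/\eta^2)$. The symbol $o_\eta(1)$ denotes a quantity that tends to zero with $\eta$, at a rate depending only on $\Delta,\delta,t$.

*Total entropy.* Given $\widehat G$, the shift $tx$ is deterministic. Lemma B.2 gives

$$\mathsf H(Y\mid\widehat G)\ge\mathbb E\log\det K+u_\eta\mathbb E|V^\circ|-o_\eta(1)N.\tag{14}$$

*Local laws.* Condition on $\widehat G$. Let $\mathbf x_a$ be the pattern $x[C_v]$ at a uniform vertex of type $a$. Let $Z_a$ be an independent complex Gaussian vector with covariance $K_a$, and let $\bar\mu_a$ be the law of $[Z_a+t\mathbf x_a]_\eta$. Define $\mathbf x_c$, $Z_c$ and $\bar\mu_c$ in the same way for colors.

Patterns of $Y$ at sufficiently distant places are conditionally independent. By Chebyshev's inequality, $n_a\mu_a-n_a\bar\mu_a=o_{\mathbb P}(N)$ in each coordinate, and likewise for colors. The map from a vector of counts $n\mu$ to $n\mathsf H(\mu)$ is continuous and homogeneous of degree one. We may therefore replace $\mu_a,\mu_c$ by $\bar\mu_a,\bar\mu_c$ in Lemma 3.1, at a cost $o(N)$.

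*Centering.* Let $\bar{\mathbf x}_c$ be the conditional mean of $\mathbf x_c$. For each label $i$ in the label set of $c$,

$$n_c\bar{\mathbf x}_c(i)=\sum_wx_w\varphi(w),$$

where $\varphi(w)$ counts the free edges $e$ of color $c$ with $w\in C_e$ if $w$ has label $i$, and is zero otherwise. This number is at most $\Delta$ and is determined by the labelled ball $B_{m_0}(w)$.

When that ball is a tree, $\mathbb E[\varphi(w)\mid G]$ is a function of the unlabelled type $\tau_{m_0}(w)$. Since $\Pi_{m_0}x=0$, the sum has conditional mean $o_{\mathbb P}(N)$ given $G$. Its conditional variance is $o_{\mathbb P}(N^2)$. As $|\bar{\mathbf x}_c(i)|\le1$, it follows that

$$\mathbb E\sum_cn_c\|\bar{\mathbf x}_c\|^2=o(N).\tag{15}$$

*Local entropies.* Let $\langle\cdot\rangle$ denote the average over a class. Since $\mathbf x_c^*K_c^{-1}\mathbf x_c\le6k_c$, Lemmas B.1 and B.2 give

$$\mathsf H(\bar\mu_a)\le\log\det K_a+u_\eta k_a+t^2\langle\mathbf x_a^*K_a^{-1}\mathbf x_a\rangle+o_\eta(1),\tag{16}$$

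$$\mathsf H(\bar\mu_c)\ge\log\det K_c+u_\eta k_c+t^2\langle\mathbf x_c^*K_c^{-1}\mathbf x_c\rangle-12t^2\|\bar{\mathbf x}_c\|^2-72t^4k_c^2-o_\eta(1).\tag{17}$$

### 3.5 Step 5: Conclusion

Insert (14), (16) and (17) into Lemma 3.1. Up to the stated errors, the determinants cancel by (11), and the multiples of $u_\eta$ cancel by (13). The class averages add up to $t^2x^*Q'x$, in which we replace $Q'$ by $Q^\circ$ using (12). The remaining terms are controlled by (8) and (15). We obtain

$$-t^2\liminf_N\frac{\mathbb E\,x^*Q^\circ x}N\le72\Delta^2t^4+\kappa+O(\gamma)+C_\eta\beta+o_\eta(1),$$

where $C_\eta$ does not depend on $\mathcal A$. Let $\beta\to0$ by enlarging $\mathcal A$, and then let $\eta\to0$. Neither limit affects $m_0$.

We have $|x^*Q_Gx-x^*Q^\circ x|\le6(N-|V^\circ|)$ and $P-\lambda_\nu=\delta-Q$. So (7) gives

$$\limsup_N\frac{\mathbb E\,x^*(P_G-\lambda_\nu)x}N\le72\Delta^2t^2+\frac\kappa{t^2}+6\rho(|B_{2r+2}(o)|>\Delta)+\delta+\frac{6\Delta^2}q+O(\gamma).$$

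Since $2\sqrt{72}<17$, we can choose $t>0$ so that the first two terms total at most $17\Delta\sqrt\kappa+\omega/4$. Choose $\delta$, $q$ and finally $\gamma$ so that each of the last three terms is at most $\omega/4$. These choices do not depend on $x$. This proves Lemma 2.4. ∎

### 3.6 Proofs of the technical lemmas

*Proof of Lemma 3.1.* Let the *skeleton* $\mathsf S$ consist of the list of depth-$\ell$ types, together with the marked edges that are not free. By (1), it determines the set of tails and the set of heads of the free edges of each color $c$. The neighbors of a free vertex have different labels, so these edges form a bijection from the tails to the heads.

Conversely, choose any such bijection for each color. Every vertex keeps its multiset of edge marks and original depth-$(\ell-1)$ neighbor types. In particular, a free vertex and its neighbors still have different labels, so the new graph is simple. Induction in (1) shows that all types up to depth $\ell$ are unchanged. The skeleton is therefore unchanged, and exactly $\prod_cn_c!$ graphs have skeleton $\mathsf S$.

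An $\ell$-local law conditioned on $\mathsf S$ is uniform on these graphs. The chain rule for relative entropy gives

$$\mathsf H(\widehat G\mid\mathsf S)\ge\mathbb E\sum_c\log n_c!-D_\ell(G).$$

Let $\Xi$ be the list of patterns $Y[C_v]$ at the free vertices. Given $\mathsf S$ and $\Xi$, the bijection of color $c$ must pair vertices whose patterns agree on the label set of $c$. Thus

$$\mathsf H(\widehat G\mid\mathsf S,\Xi)\le\mathbb E\sum_c\sum_\sigma\log\big[(n_c\mu_c(\sigma))!\big],$$

where $\sigma$ ranges over patterns. Subtracting and using Stirling's formula,

$$\mathsf I(\widehat G;\Xi\mid\mathsf S)\ge\mathbb E\sum_cn_c\mathsf H(\mu_c)-D_\ell(G)-O(\log N).$$

Here and below, the constant in $O(\log N)$ may depend on $\mathcal A$ and $\mathcal Y$. Specifying first the laws $\mu_a$, and then the arrangement within each class, gives

$$\mathsf H(\Xi\mid\mathsf S)\le\mathbb E\sum_an_a\mathsf H(\mu_a)+O(\log N).$$

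Since $\mathsf S$ is a function of $\widehat G$, we have $\mathsf H(\Xi\mid\widehat G)=\mathsf H(\Xi\mid\mathsf S)-\mathsf I(\widehat G;\Xi\mid\mathsf S)$.

Finally, $\widehat G$ and $\Xi$ determine $Y$ at every good free vertex. The other good vertices are active but not free. Their values contribute at most $(\beta N+o(N))\log|\mathcal Y|$ to the entropy. ∎

*Proof of Lemma 3.2.* Identity (9) is an infinite version of the inverse covariance formula for decomposable Gaussian models [20]. Let $Q''$ denote its right side. This is a bounded operator, since each row meets at most $2\Delta$ blocks. It suffices to show that $Q''\Gamma\mathbf e_w=\mathbf e_w$ for every good $w$, where $\mathbf e_w$ is the coordinate vector.

For $v\ne w$, let $e$ be the edge at $v$ that points toward $w$. We claim that

$$\Gamma_{C_v}^{-1}\Gamma\mathbf e_w=\Gamma_{C_e}^{-1}\Gamma\mathbf e_w .\tag{18}$$

If $w\in C_e$, both sides equal $\mathbf e_w$. Otherwise, split $V^\circ\setminus C_e$ into the part $I$ on the side of $e$ containing $v$ and the part $J$ on the other side. Then $w\in J$ and $C_v\setminus C_e\subset I$.

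The distance between $I$ and $J$ exceeds $r$, so $Q^\circ_{I\cup J}$ is block diagonal. Its inverse is the Schur complement of $\Gamma_{C_e}$ in $\Gamma$. Hence

$$\Gamma_{I,w}=\Gamma_{I,C_e}\Gamma_{C_e}^{-1}\Gamma_{C_e,w}.$$

So the vector $y=\Gamma_{C_e}^{-1}\Gamma\mathbf e_w$ is supported in $C_v$ and satisfies $\Gamma y=\Gamma\mathbf e_w$ on $C_v$. This proves (18).

The map $v\mapsto e$ is a bijection from the vertices other than $w$ to the edges. All terms in $Q''\Gamma\mathbf e_w$ therefore cancel, except $\Gamma_{C_w}^{-1}\Gamma\mathbf e_w=\mathbf e_w$. This proves (9).

For (10), replace $Q^\circ$ by $Q^\circ+z$ with $z\ge0$. Identity (9) still holds, and $d\Gamma/dz=-\Gamma^2$. For each block $C$,

$$\frac d{dz}\log\det\Gamma_C=-\sum_{w\in C}(\Gamma_C^{-1}\Gamma^2)(w,w).$$

All these terms are bounded. Transport the term indexed by $w$ from the root to $w$. By (9), the right side of (10) then has derivative

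$$-\mathbb E\big[\mathbf 1_{o\in V^\circ}((Q^\circ+z)\Gamma^2)(o,o)\big]=-\mathbb E\big[\mathbf 1_{o\in V^\circ}\Gamma(o,o)\big].$$

This is also the derivative of the left side.

As $z\to\infty$, the operator $z\Gamma$ tends uniformly to the identity. By mass transport and the first identity in (8), both sides of (10) equal $-\mathbb P(o\in V^\circ)\log z+o(1)$. Their difference is constant in $z$, so it is zero. ∎

## 4 Future Directions

**The cost of an outlier at fixed degree.** Theorem 1.8 suggests that the dependence on $\sqrt\kappa$ in Theorem 1.4 is not optimal. We have no exact rate at fixed degree comparable to Theorem 1.9. We also have no closed formula for $\operatorname{spec}\mathcal M$ for a general limit $\rho$.

**Limits with cycles.** The tree structure is used in the rewiring of Lemma 3.1 and in the identities of Lemma 3.2. Random maps of high genus are a natural test case for extending both to other local limits.

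## Appendix A. Verification of the Hypotheses

**Entropy deficit.** In a block model with the blocks as marks, the probability of a graph depends only on the marks and on the numbers of edges between blocks. These are functions of the depth-one types. The same is true of having a given degree sequence, and of being a lift of a fixed simple graph when vertices are marked by their projections. All these models are therefore $1$-local. Conditioning or reweighting by a function of the depth-$\ell$ types, with $\ell\geq1$, gives an $\ell$-local law. A law at relative entropy $o(N)$ from such a law has $\kappa=0$ by definition.

Now let $G$ have law proportional to $e^{F_N}\pi_N$, where $\pi_N$ is $1$-local. Suppose that for every $\varepsilon>0$ there is $\ell\geq1$ such that, for large $N$, the energy $F_N$ is uniformly within $\varepsilon N$ of a function $F_{N,\ell}$ of the depth-$\ell$ types. The density of $\mathrm{Law}(G)$ with respect to the law proportional to $e^{F_{N,\ell}}\pi_N$ is at most $e^{2\varepsilon N}$. Hence $D_\ell\le2\varepsilon N$, and $\kappa=0$.

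**Small sets.** Suppose that $\mathbb P(F\subset G)\le(C/N)^{|F|}$ for all edge sets $F$ with $|F|\le cN$. A union bound shows that some set of $k\le\alpha N$ vertices spans more than $(1+\eta)k$ edges with probability at most $\sum_{k\le\alpha N}(C'(k/N)^\eta)^k$. For small $\alpha$ this tends to zero, so Assumption 1.5(a) holds.

## Appendix B. Technical Lemmas

**Lemma B.1 (Perturbed Gaussian entropy).** *Let $Z$ be complex Gaussian with covariance $K\succ0$. Let $y$ be independent of $Z$, with $y^*K^{-1}y\le b$ almost surely. Then*

$$0\le\log\det(\pi eK)+\mathbb E\,y^*K^{-1}y-\mathsf h(Z+y)\le2(\mathbb Ey)^*K^{-1}(\mathbb Ey)+2b^2 .$$

*Proof.* After a linear change of variables, $K$ is the identity. The middle expression is then the relative entropy of $Z+y$ with respect to $Z$. By Jensen's inequality, it is at most the logarithm of the second moment of the likelihood ratio. That moment equals $\mathbb E\exp(2\operatorname{Re}y^*y')$, where $y'$ is an independent copy of $y$. The exponent lies in $[-2b,2b]$ and has mean $2\|\mathbb Ey\|^2$. Hoeffding's lemma gives the bound. ∎

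**Lemma B.2 (Quantization).** *Let $U=Z+y\in\mathbb C^k$, where $Z$ is complex Gaussian with covariance between $a^{-1}$ and $a$, and $y$ is independent of $Z$ with $\|y\|_\infty\le a$. As $\eta\to0$,*

$$\mathsf H([U]_\eta)=\mathsf h(U)-2k\log\eta+o(1),$$

*where the error is bounded in terms of $a,k,\eta$ only. Moreover,*

$$\mathsf H([U]_\eta)\ge\mathsf h(U)-2k\log\eta-k\cdot o(1),$$

*where this $o(1)$ depends only on $a$ and $\eta$.*

*Proof.* For fixed $a$ and $k$, the densities $f$ of such vectors are uniformly Lipschitz and bounded by $Ce^{-c\|u\|^2}$. The unbounded cells have total mass at most $Ce^{-c/\eta^2}$, and their number is polynomial in $1/\eta$. Thus

$$\mathsf H([U]_\eta)+2k\log\eta=-\int f_\eta\log f_\eta+o(1),$$

where $f_\eta$ is the average of $f$ on each bounded cell, and is zero elsewhere. The functions $f_\eta$ converge uniformly to $f$ and obey a common Gaussian bound. This gives the first claim.

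For the second claim,

$$\mathsf h(U)-\mathsf H([U]_\eta)=\mathsf h(U\mid[U]_\eta)\le\sum_i\mathsf h(U_i\mid[U_i]_\eta).$$

By the first claim in dimension one, each summand equals $2\log\eta+o(1)$. ∎
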